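\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Asymptotic Stability and Soliton Resolution for Wave Trains\\ in the Camassa-Holm Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
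\maketitle

\begin{abstract}
We determine the large-time behavior of finite-energy perturbations of any smooth periodic traveling wave of the Camassa-Holm (CH) equation on the line. The perturbation is an arbitrary element of $H^1(\R)$, and it may be combined with a phase modulation whose derivative is square integrable. No smallness or sign condition is imposed, so the solution may break. We prove that the conservative solution is global and resolves into solitons riding on the wave train. Away from the solitons it approaches the translates of the original wave in the local energy norm, uniformly in space. No soliton travels at the speed of the wave, so in its own frame every wave train attracts all of these solutions. For compactly supported perturbations we also show that the phase converges along rays, and we compute the limit. The proof uses Hardy space estimates for Weyl solutions in place of nonlinear steepest descent.
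\end{abstract}

\section{Introduction}

This paper concerns the large-time behavior of perturbed periodic traveling waves, or wave trains, of the Camassa-Holm (CH) equation
\begin{equation}\label{e:ch}
u_t-u_{txx}+3uu_x=2u_xu_{xx}+uu_{xxx},\qquad x\in\R,
\end{equation}
the integrable shallow water model of \cite{CH93}. Solutions of \eqref{e:ch} can break in finite time. Those in $H^1(\R)$ continue past breaking as conservative solutions \cite{BC07,HR07}.

Slow modulations of wave trains are described formally by Whitham's theory. Abenda and Grava \cite{AG05} derived the Whitham system for \eqref{e:ch} and showed that it is hyperbolic. Johnson and Oregero \cite{JO24} proved, under non-degeneracy conditions, that strict hyperbolicity forces the $L^2(\R)$-spectrum of the linearized equation to be purely imaginary near the origin. That result is linear, and the nonlinear stability theorems of \cite{EJ24,GMNP22} concern perturbations with the period of the wave. They leave open the question behind modulation theory: what becomes of a wave train on the line after it has been disturbed?

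Answers are available in neighboring settings. For \eqref{e:ch} on a constant background, long-time asymptotics were obtained in \cite{BKST09,ET13}, and the asymptotic stability of peakons and smooth solitons in \cite{Mo18,CLLW26}. For cnoidal waves of the Korteweg-de Vries (KdV) equation, Rodrigues \cite{Ro18} proved linear asymptotic stability, and Bukieda and de Rijk \cite{BdR26} recently proved nonlinear stability under localized perturbations. The closest results to ours are those of Kamvissis and Teschl \cite{KT12} for the Toda lattice and of Mikikits-Leitner and Teschl \cite{MT12} for KdV. Using nonlinear steepest descent, they showed that a short-range perturbation of a finite-gap solution leaves behind a phase shift that depends on $x/t$. That method starts from scattering data, which a general finite-energy perturbation does not have. We know of no earlier description of the large-time dynamics of \eqref{e:ch} on a non-constant periodic background.

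Here we give such a description in the whole energy space. Up to the symmetry $u\mapsto-u(-x,t)$, a smooth non-constant periodic wave $\phi(x-ct)$ has $c>0$ and satisfies
\begin{equation}\label{e:profile}
(\phi')^2=\frac{\Pi(c-\phi)}{c-\phi},\qquad
\Pi(z):=z^3-2cz^2+(c^2+2E)z-2a=\prod_{i=1}^3(z-z_i),
\end{equation}
where $0<z_3<z_2<z_1$ and $c-\phi$ oscillates between $z_3$ and $z_2$; see \cite[Section 2.1]{JO24}. We denote the period by $\ell$ and place a crest at $x=0$. The isospectral problem of \eqref{e:ch} is
\begin{equation}\label{e:iso}
-f''+\frac14f=\frac1{2z}(u-u_{xx})f.
\end{equation}
For $u=\phi$ its spectrum is $\Sigma:=[0,z_3]\cup[z_2,z_1]$, and for $z\notin\Sigma$ its Floquet solutions grow or decay at an exponential rate $\kappa(z)>0$; see Section \ref{s:wave}. Let $R(z)=\sqrt{z\Pi(z)}$ be the branch on $\C\setminus\Sigma$ with $R\sim z^2$ at infinity, and set
\begin{equation}\label{e:V}
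\Omega(z):=\frac{R(z)}{2z},\qquad
\V(s):=c+\lim_{\eps\downarrow0}\frac{\Re\Omega(s+i\eps)}{\kappa(s+i\eps)},\qquad s\in\R\setminus\partial\Sigma.
\end{equation}
The function $\V$ is the group velocity on $\Sigma$ and the soliton velocity off $\Sigma$. We measure the local distance from a solution to the wave train by
\[
d(x,t):=\inf_{\theta\in\R}\|u(x+\cdot,t)-\phi(\theta+\cdot)\|_{H^1(-1,1)}.
\]

\begin{theorem}\label{T:main}
Let $\phi$ be any wave train as in \eqref{e:profile}, and let
\begin{equation}\label{e:data}
u_0(x)=\phi(x+\theta_0(x))+v_0(x),\qquad \theta_0'\in L^2(\R),\quad v_0\in H^1(\R).
\end{equation}
Let $\E$ be the at most countable set of $z\in\R\setminus\Sigma$ for which \eqref{e:iso} with $u=u_0$ has a non-zero solution in $H^1(\R)$. The conservative solution of \eqref{e:ch} with datum $u_0$ is global and bounded, and there are curves $x_s(t)=\V(s)t+o(t)$, $s\in\E$, with the following properties.
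\begin{itemize}
\item[(i)] For every $\eps>0$ there are $r>0$ and a finite set $\E'\subset\E$ such that $d(x,t)<\eps$ whenever $t>r$ and $|x-x_s(t)|>r$ for all $s\in\E'$.
\item[(ii)] Let $s\in\E$. Every sequence $t_n\to\infty$ has a subsequence along which $u(x_s(t_n)+\cdot,t_n)$ converges locally uniformly to a soliton on $\phi$, in the sense of Definition \ref{d:sol}. This soliton has at most three eigenvalues. They include $s$, and all have the velocity $\V(s)$.
\item[(iii)] There is $\delta>0$, depending only on $\phi$, such that
\[
\lim_{t\to\infty}\ \sup_{|x-ct|\le\delta t}d(x,t)=0.
\]
Moreover, $\sup_{x\in\R}d(x,t)\to0$ if and only if $\E$ is empty.
\end{itemize}
\end{theorem}

There is no restriction on the amplitude of the wave or the size of the perturbation, and no non-degeneracy or strict hyperbolicity hypothesis. The class \eqref{e:data} contains the modulated wave trains of Whitham's theory whose frequency, mass and momentum differ from constants by $H^1$ functions. In this class the phase can be unbounded already at $t=0$. For compactly supported perturbations it has an explicit limit.

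\begin{theorem}\label{T:phase}
Suppose that $u_0-\phi\in H^1(\R)$ has compact support, and let $\T$ be the transmission coefficient \eqref{e:T}. For $v\in\R\setminus\V(\E)$ define, modulo $\ell$,
\begin{equation}\label{e:phase}
\vartheta(v):=\sum_{s\in\E,\ \V(s)>v}\Theta(s)-\frac1\pi\int_{\{s\in\Sigma:\ \V(s)>v\}}\log|\T(s)|\,\Im\frac1{\Omega(s+i0)}\,ds,
\end{equation}
where $\Theta(s)$ is the integral of $1/\Omega$ to $s$ from a finite endpoint of the component of $\R\setminus\Sigma$ containing $s$. Then along any curve $x(t)=vt+o(t)$,
\[
u(x(t)+\cdot,t)-\phi\big(x(t)-ct-\vartheta(v)+\cdot\big)\to0\quad\text{in }H^1_{\rm loc}(\R)\text{ as }t\to\infty.
\]
The value $v=c$ is always admissible, so $u(ct+\cdot,t)\to\phi(\cdot-\vartheta(c))$ in $H^1_{\rm loc}(\R)$.
\end{theorem}

\begin{remark}
The band edges $z_1,z_2,z_3$ are Riemann invariants of the Whitham system, and the limits of $\V$ there are its characteristic speeds \cite{AG05,FFM80}. These speeds are therefore the rays on which the domain of integration in \eqref{e:phase} reaches a singularity of the weight $1/\Omega$. This interpretation is not used in the proofs.
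\end{remark}

\begin{remark}
By asymptotic stability we mean the convergence stated above. We do not obtain a rate of convergence, or a bound on $d(x,t)$ in terms of the size of the perturbation.
\end{remark}

We prove Theorem \ref{T:main} by showing that every local limit of the solution at large times is reflectionless. The model for such a statement is Remling's theorem \cite{Re11} on spatial limits of Jacobi matrices. His proof uses a monotonicity of spatial transfer matrices that the time evolution lacks. Instead, we compute by potential theory the growth rate of the Weyl solutions along each space-time ray. We then remove their fast oscillation by a local outer factorization, and pass to a weak limit in the linear relation that connects them on $\Sigma$. The main spectral input is a local Szeg\H{o} condition of the type found by Deift and Killip \cite{DK99,K02}, which we prove by a transfer matrix argument in the spirit of Denisov \cite{De09}. Hardy space methods for scattering under a Szeg\H{o} condition appear in the work of Volberg and Yuditskii \cite{VY02}. The form of \eqref{e:iso} that survives wave breaking is due to Eckhardt and Kostenko \cite{EK14,E17}.

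The paper is arranged as follows. Section \ref{s:basic} treats the isospectral problem, the conservative flow and the spectrum of a wave train. Section \ref{s:spec} studies the spectrum of the data \eqref{e:data}, and Section \ref{s:limits} identifies the large-time limits. The two theorems are proved in Sections \ref{s:proof} and \ref{s:phase}. The conservative solution is constructed in Appendix \ref{a:flow}.

\section{Basic Properties of the Camassa-Holm Flow}\label{s:basic}

This section collects the facts about \eqref{e:iso} that we need for coefficients which neither decay nor have a sign. We write $\C_+$ for the upper half-plane and $\Sigma^\circ$ for the interior of $\Sigma$. A Herglotz function is a holomorphic map $\C_+\to\C_+$. Boundary values on $\R$ are always taken from $\C_+$.

\subsection{The Isospectral Problem}

A \emph{state} is a pair $(u,\nu)$, where $u\in H^1_{\rm loc}(\R)$ is real and $\nu$ is a measure, such that
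\[
\tilde\nu:=\nu-u_x^2\,dx\ge0,\qquad \sup_x\big(|u(x)|+\nu([x,x+1])\big)<\infty.
\]
The measure $\tilde\nu$ records energy that has concentrated. States converge if $u$ converges locally uniformly and $\nu$ vaguely. A uniformly bounded sequence of states has a subsequence converging to a state. We put
\[
P(x):=\frac14\int e^{-|x-x'|}\big(2u^2\,dx'+d\nu(x')\big),
\]
so that for $\tilde\nu=0$ equation \eqref{e:ch} reads $u_t+uu_x+P_x=0$.

For $z\ne0$ we consider the system for $F=(f,h)^T$,
\begin{equation}\label{e:sys}
f'=\frac{u_xf+h}{2z},\qquad h'=\Big(\frac z2-u\Big)f-\frac{\nu f+u_xh}{2z},
\end{equation}
with $f$ continuous and $h$ left-continuous. When $\tilde\nu=0$ this is \eqref{e:iso}. The Wronskian $W(F_1,F_2)=f_1h_2-f_2h_1$ is constant, and solutions satisfy
\begin{equation}\label{e:mono}
d\Im(\bar fh)=2\Im z\,\Big[\big(|f'|^2+\tfrac14|f|^2\big)dx+|f/2z|^2\,d\tilde\nu\Big].
\end{equation}
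By Gronwall's inequality, transfer matrices over intervals of length at most one are bounded by $\exp C(|z|+|z|^{-1})$.

Give $H^1(\R)$ the norm $\|f\|^2=\int|f'|^2+\frac14|f|^2$. Its reproducing kernel is the unit vector $e_x=e^{-|\cdot-x|/2}$. On $H^1(\R)\times L^2(\tilde\nu)$ define a bounded self-adjoint operator $\K$ by
\[
\langle\K(f_1,k_1),(f_2,k_2)\rangle=\frac12\int\big(uf_1\bar f_2+u_x(f_1\bar f_2)'\big)dx+\frac12\int(k_1\bar f_2+f_1\bar k_2)\,d\tilde\nu .
\]
For $z\neq0$, the equation $\K(f,k)=z(f,k)$ is equivalent to $k=f/2z$ together with \eqref{e:sys}. We identify $e_x$ with $(e_x,0)$, denote its spectral measure by $\rho_x$, and set
\[
g(z;x):=\langle(z-\K)^{-1}e_x,e_x\rangle=\int\frac{d\rho_x(s)}{z-s}.
\]
The vectors $e_x$ and $\K e_x$, $x\in\R$, span a dense subspace. Hence the spectrum of $\K$ is the smallest closed set supporting all the probability measures $\rho_x$.

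\begin{lemma}\label{L:weyl}
Let $(u,\nu)$ be a state with $\|\K\|\le\Lambda$.
\begin{itemize}
\item[(i)] The first two moments of $\rho_x$ are $u(x)$ and $P(x)+\frac12u(x)^2$.
\item[(ii)] For $z\in\C_+$ there are non-zero solutions $F_\pm$ of \eqref{e:sys}, unique up to scalars, that tend to zero at $\pm\infty$. The functions $N_\pm:=\mp h_\pm/2f_\pm$ are Herglotz in $z$, and
\begin{equation}\label{e:g}
g=\frac1{N_++N_-}=\frac{2f_+f_-}{W(F_+,F_-)}.
\end{equation}
\item[(iii)] If $|z|\ge2\Lambda$, then $|N_+-\frac12(z-u)|\le2\Lambda^2/|z|$.
\item[(iv)] If uniformly bounded states converge to $(u,\nu)$, then $g(z;x)$ converges to the corresponding function for all $x\in\R$ and $z\in\C_+$. So do $N_\pm(z;x)$ when $\nu(\{x\})=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\sigma=\sgn(\cdot-x)$. For real $f,\chi\in H^1$, integration by parts gives
\begin{align*}
\langle f,\chi\rangle&=f(x)\chi(x)+\int(f'+\tfrac\sigma2f)(\chi'+\tfrac\sigma2\chi),\\
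\langle\K e_x,(\chi,0)\rangle&=u(x)\chi(x)+\frac12\int e_x(u_x+\sigma u)(\chi'+\tfrac\sigma2\chi).
\end{align*}
Thus $\K e_x=(f,e_x/2)$, where
\begin{equation}\label{e:Ke}
f(x)=u(x),\qquad f'+\tfrac\sigma2f=\tfrac12e_x(u_x+\sigma u).
\end{equation}
The first moment is $f(x)$. The second is $\|\K e_x\|^2$, which equals $P+u^2/2$ because $\int e_x^2\sigma(u^2)'=\int e_x^2u^2-2u(x)^2$.

(ii) Write $(z-\K)^{-1}e_x=(f,f/2z)$ and $h=2zf'-u_xf$. Then $(f,h)\in L^2$ solves \eqref{e:sys} with the source $-2\delta_x$ added to the second equation, and $f(x)=g\ne0$. Its restrictions to the two sides of $x$ define $F_\pm$, holomorphically in $z$. They tend to zero by the bound on transfer matrices, and they are unique because the Wronskian is constant. By \eqref{e:mono}, $\mp\Im(\bar f_\pm h_\pm)>0$. Hence $f_\pm$ never vanishes and $N_\pm$ is Herglotz. The jump condition at $x$ is \eqref{e:g}.

(iii) The measure in the Herglotz representation of $1/g$ is supported in $[-\Lambda,\Lambda]$. Its mass is the variance of $\rho_x$, and it dominates the measure of $N_+$. So $N_+$ differs from an affine function of $z$ by at most $2\Lambda^2/|z|$ for $|z|\ge2\Lambda$. The Neumann series for the resolvent and \eqref{e:Ke} show that $z(f_+'/f_++\frac12)\to\frac12(u_x+u)$ in $L^2_{\rm loc}$ as $z\to\infty$. Since $N_+=\frac12u_x-zf_+'/f_+$, the affine function is $\frac12(z-u)$ for almost every $x$. The estimate extends to every $x$ by left-continuity.

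(iv) For the pairs $(f_n,h_n)$ constructed in (ii), $f_n$ is bounded in $H^1$ and $h_n$ in $L^2$. By the equation, $h_n$ is also bounded in $BV_{\rm loc}$. Along a subsequence $f_n$ converges locally uniformly and $h_n$ in $L^2_{\rm loc}$, while $\partial_xu_n\rightharpoonup u_x$ in $L^2_{\rm loc}$. The limit solves the resolvent equation for $(u,\nu)$, whose solution is unique. This proves the convergence of $g$. If $\nu(\{x\})=0$, the variation of $h_n$ on a short interval around $x$, apart from the jump $-2$, is small for large $n$. The convergence of $N_\pm$ follows.
\end{proof}

\subsection{Conservative Solutions}

As in \cite{BC07,HR07}, the conservative solution is defined by the Lagrangian form of \eqref{e:ch}, which is a system of ordinary differential equations. It agrees with the classical solution for as long as the latter exists with $u$ and $u_x$ bounded. Because our data do not decay, we give the construction and the proof of the next result in Appendix \ref{a:flow}.

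\begin{proposition}\label{P:flow}
Let $(u_0,(u_0')^2dx)$ be a state. The conservative solution $(u,\nu)(t)$ exists for all $t$ and is a uniformly bounded family of states. It has $\tilde\nu(t)=0$ for almost every $t$, and $u$ is a weak solution of \eqref{e:ch}.

There is a matrix $\Phi(z;x,t)$ of determinant one, holomorphic in $z\ne0$ and real for real $z$, with $\Phi(z;0,0)=I$, whose columns solve \eqref{e:sys} for the state at time $t$. If $\Phi(z;x,t)F^0$ decays, or decays exponentially, as $x\to\pm\infty$ at one time, then it does so at all times. With $L=1+|x|+|t|$,
\begin{equation}\label{e:Phi}
\log\|\Phi(z;x,t)\|\le CL\big(|z|^2+|z|^{-1}\big).
\end{equation}
Finally, let a superscript $0$ denote values at $(x,t)=(0,0)$, and normalize the Weyl solutions as
\begin{equation}\label{e:norm}
F_\pm(z;x,t):=\Phi(z;x,t)\,(1,\mp2N_\pm^0(z))^T.
\end{equation}
Then, for $z\in\C_+$ with $|z|$ large,
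\begin{equation}\label{e:infty}
\log f_+(z;x,t)=\tfrac12(zt-x)+O(L/|z|).
\end{equation}
\end{proposition}

We use the normalization \eqref{e:norm} from now on. By \eqref{e:g},
\begin{equation}\label{e:gff}
g(z;x,t)=g^0(z)f_+(z;x,t)f_-(z;x,t).
\end{equation}

\subsection{The Spectrum of a Wave Train}\label{s:wave}

Put $y=c-\phi$ and $S(z)=\Pi(z)/z=4\Omega(z)^2$. By \eqref{e:profile} we have $(\phi')^2=S(y)$, $2\phi''=-S'(y)$ and $\phi-\phi''=a/y^2$. The identity
\[
S(z)-S(y)-(z-y)S'(y)=(z-y)^2\Big(1-\frac{2a}{zy^2}\Big)
\]
then says that, for $z\notin[z_3,z_2]\cup\{0\}$, the functions
\begin{equation}\label{e:floq}
p_\pm(z;x)=\Big(\frac{z-y(x)}{z-z_3}\Big)^{1/2}\exp\Big(\mp\Omega(z)\int_0^x\frac{dx'}{z-y(x')}\Big)
\end{equation}
solve \eqref{e:iso} with $u=\phi$. They are the first components of the solutions of \eqref{e:sys} with initial vectors
\[
\mathbf e_\pm=(1,\mp2N_\phi)^T,\qquad N_\phi(z):=\frac{R(z)}{2(z-z_3)}.
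\]
These vectors form a holomorphic basis on $\C\setminus\Sigma$. On $\Sigma^\circ$ we have $N_\phi\in i\R_+$ and $\mathbf e_-=\bar{\mathbf e}_+$. The monodromy matrix $\mathbf M(z)$ over $[0,\ell]$ satisfies $\mathbf M\mathbf e_\pm=\mu^{\pm1}\mathbf e_\pm$, where
\begin{equation}\label{e:mu}
\mu=\mathbf M_{11}-2N_\phi\mathbf M_{12}=\exp\Big(-\Omega(z)\int_0^\ell\frac{dx}{z-y(x)}\Big).
\end{equation}
The first expression continues $\mu$ holomorphically to $\C\setminus\Sigma$. The second shows that $|\mu|=1$ on $\Sigma^\circ$ and $\mu(\infty)=e^{-\ell/2}$.

By \eqref{e:mono}, $|\mu|\ne1$ for non-real $z$. Connectedness and the maximum principle then give $|\mu|<1$ on $\C\setminus\Sigma$. Therefore $N_\phi$ is the Weyl function of $\phi$ at $x=0$ on both sides, and $\kappa=-\ell^{-1}\log|\mu|$ is positive and harmonic on $\C\setminus\Sigma$. It vanishes on $\Sigma^\circ$, where its upward normal derivative is positive by Hopf's lemma. Near $z_i$ the function $\mu$ is holomorphic in $\sqrt{z-z_i}$. Together with \eqref{e:mu} this gives
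\begin{equation}\label{e:kappa}
\kappa=O(|z-z_i|^{1/2})\ \text{ at }z_i,\qquad \kappa=\kappa_0\Re(-z)^{-1/2}+o(1)\ \text{ at }0,\qquad\kappa(\infty)=\tfrac12,
\end{equation}
with $\kappa_0>0$. We also note that $\Omega=\frac12(z-c)+O(1/z)$ at infinity.

\begin{lemma}\label{L:speed}
There is $\delta>0$ such that $|\V-c|\ge2\delta$ on $\R\setminus\Sigma$. For each $v\in\R$, the equation $\V(s)=v$ has at most three solutions in $\R\setminus\Sigma$ and at most three in $\Sigma^\circ$.
\end{lemma}

\begin{proof}
Off $\Sigma$ we have $|\V-c|=|\Omega|/\kappa>0$, so the first claim follows from \eqref{e:kappa}.

Let $\Gamma=\Omega+(v-c)\ell^{-1}\log\mu$. The function $zR\Gamma'$ is holomorphic off $\Sigma$, real on the real axis, bounded near $\partial\Sigma$ and asymptotic to $z^3/2$. It is therefore a cubic polynomial. On $\Sigma^\circ$, the equation $\V=v$ means $\Gamma'=0$. Off $\Sigma$ it means $\Re\Gamma=0$, and $\Re\Gamma$ also vanishes at $z_1,z_2,z_3$. By Rolle's theorem, the number of zeros of $\Re\Gamma$ in $(-\infty,0)$, $(z_3,z_2)$ and $(z_1,\infty)$ exceeds the number of critical points there by at most $1$, $-1$ and $0$, respectively.
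\end{proof}

\section{Spectral Theory of a Perturbed Wave Train}\label{s:spec}

From here on $u_0$ is as in \eqref{e:data}. We show that its spectrum is discrete off $\Sigma$ and that its Weyl functions satisfy a local Szeg\H{o} condition on $\Sigma$. We argue on the right half-line; the left one is handled by reflection.

Choose $\eta_j$ with $\eta_j+\theta_0(\eta_j)=j\ell$. Since $\theta_0'\in L^2$, such points exist and $\eta_{j+1}-\eta_j\to\ell$. For large $j$ let $\eps_j=\|\theta_0'\|_{L^2(\eta_j,\eta_{j+1})}+\|v_0\|_{H^1(\eta_j,\eta_{j+1})}$. Then $\sum\eps_j^2<\infty$ and
\[
|\eta_{j+1}-\eta_j-\ell|+\|u_0-\phi(\cdot-\eta_j)\|_{H^1(\eta_j,\eta_{j+1})}\le C\eps_j.
\]
The transfer matrix from $\eta_j$ to $\eta_{j+1}$ is thus $\mathbf M+O(\eps_j)$, locally uniformly in $z\ne0$. In the basis $\mathbf e_\pm$, and away from $\partial\Sigma$, its inverse has the form
\[
\begin{pmatrix}\alpha_j&\beta_j\\ \beta_j^*&\alpha_j^*\end{pmatrix}=\begin{pmatrix}\mu^{-1}&0\\0&\mu\end{pmatrix}+O(\eps_j).
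\]
On $\Sigma^\circ$ the stars are complex conjugates and $|\alpha_j|^2-|\beta_j|^2=1$. A solution written as $F(\eta_j)=\tau_j(\mathbf e_++r_j\mathbf e_-)$ obeys
\begin{equation}\label{e:rec}
r_j=\frac{\beta_j^*+\alpha_j^*r_{j+1}}{\alpha_j+\beta_jr_{j+1}},\qquad \tau_j=(\alpha_j+\beta_jr_{j+1})\tau_{j+1}.
\end{equation}

\subsection{Analysis off the Bands}

Let $s\in\R\setminus\Sigma$. On a small disc about $s$, $|\mu|$ is bounded by a constant less than one. For large $j$ the maps $r_{j+1}\mapsto r_j$ are then uniform contractions of the closed unit disc. Their backward iterates converge to a solution of \eqref{e:rec} that is holomorphic in $z$ and real for real $z$, and for which $\tau_j$ decays exponentially. Propagating by $\Phi$, we obtain non-zero solutions $\tilde F_\pm(z;x,t)$ that are holomorphic near $s$ and decay exponentially at $\pm\infty$. For non-real $z$ they are multiples of $F_\pm$.

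The Wronskian $W(\tilde F_+,\tilde F_-)$ does not depend on $(x,t)$, and its zeros are the points of $\E$. Hence $\E$ is discrete in $\R\setminus\Sigma$. By \eqref{e:g}, the spectrum of $\K(t)$ lies in $\Sigma\cup\E$ for all $t$. Each $s\in\E$ is a simple eigenvalue of $\K(t)$, with a real normalized eigenvector $\Psi_s=(\psi_s,\psi_s/2s)$. Since $g$ has only simple poles, the Wronskian has a simple zero at $s$. Taking residues in \eqref{e:g} gives
\begin{equation}\label{e:res}
\rho_{x,t}(\{s\})=\psi_s(x,t)^2=C_s^+\tilde f_+(s;x,t)^2=C_s^-\tilde f_-(s;x,t)^2,
\end{equation}
with constants independent of $(x,t)$.

\begin{lemma}\label{L:center}
For $s\in\E$ there are a curve $x_s(t)$ and a constant $C_s$ such that, for all $x$ and $t$,
\[
|x-x_s(t)|\,|\psi_s(x,t)|\le C_s,\qquad \max_{|x'-x_s(t)|\le C_s}|\psi_s(x',t)|\ge1/C_s .
\]
\end{lemma}

\begin{proof}
Multiplication by $x$ can be moved from one argument to the other in the form defining $\K$. Since $\K\Psi_s=s\Psi_s$, we find for compactly supported real $(f,k)$ that
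\[
\langle(s-\K)x\Psi_s,(f,k)\rangle=s\int(\psi_sf'-\psi_s'f)\,dx.
\]
Thus $\|(s-\K)x\Psi_s\|\le2|s|$. The distance from $s$ to the rest of the spectrum is bounded below independently of $t$. With $x_s=\langle x\Psi_s,\Psi_s\rangle$ it follows that $\|(x-x_s)\Psi_s\|\le C_s$, which implies the first bound. The second follows from the first and from
\[
s^2=\langle\K\Psi_s,\Psi_s\rangle^2\le C\sum_{j\in\mathbb Z}\ \max_{[j,j+1]}\psi_s^2 .\qedhere
\]
\end{proof}

\subsection{Analysis on the Bands}

\begin{proposition}\label{P:szego}
The functions $\log\Im N_\pm^0$ belong to $L^1_{\rm loc}(\Sigma^\circ)$.
\end{proposition}

\begin{proof}
Let $I=[s_1,s_2]\subset\Sigma^\circ$, and let $D\subset\C_+$ be the half-disc with diameter $I$. On $\bar D$ we have $\Im N_\phi\ge c_0$ and $|\mu|\le1-c_0\Im z$ for some $c_0>0$. Fix a large $j_0$. For $J>j_0$ consider the solution with $F(\eta_J)=\mathbf e_+$, so that $r_J=0$. By \eqref{e:mono}, $N_j:=-h(\eta_j)/2f(\eta_j)$ lies in $\C_+$ for $j\le J$ and $z\in\bar D$. Hence
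\[
r_j=\frac{N_\phi-N_j}{N_\phi+N_j}
\]
is holomorphic in $D$, continuous on $\bar D$ and bounded independently of $j$ and $J$. Now \eqref{e:rec} gives $r_j=\mu^2r_{j+1}+O(\eps_j)$. By Young's inequality, $(\sum_{j\ge j_0}|r_j|^2)^{1/2}\le C/\Im z$. Therefore
\[
\Xi(z):=\sum_{j=j_0}^{J-1}\log\Big(1+\frac{\beta_j}{\alpha_j}r_{j+1}\Big)\quad\text{satisfies}\quad|\Xi(z)|\le\frac C{\Im z}.
\]
On $I$ we have $1-|r_{j+1}|^2=|\alpha_j+\beta_jr_{j+1}|^2(1-|r_j|^2)$, and so
\[
-\log(1-|r_{j_0}|^2)=\sum_{j=j_0}^{J-1}\log(1+|\beta_j|^2)+2\Re\Xi.
\]
The sum is bounded independently of $J$. The polynomial $q(z)=(z-s_1)(s_2-z)$ has modulus $|I|\Im z$ on the circular part of $\partial D$. Cauchy's theorem gives $|\int_Iq\,\Xi\,ds|\le C$, and thus
\begin{equation}\label{e:entropy}
-\int_Iq\log(1-|r_{j_0}|^2)\,ds\le C .
\end{equation}

Let $J\to\infty$ along a subsequence on which every $r_j$ converges locally uniformly in $D$. For $z\in D$ the limit is square summable in $j$, and the corresponding $\tau_j$ decay exponentially. The limit therefore represents the Weyl solution. The boundary values of $r_{j_0}$ converge weakly in $L^2(I)$, and the functional in \eqref{e:entropy} is convex and lower semicontinuous. So \eqref{e:entropy} holds for the Weyl solution. On $I$,
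\[
\Im N_{j_0}=|N_\phi|\frac{1-|r_{j_0}|^2}{|1+r_{j_0}|^2},\qquad \Im N_+^0\ge\frac{\Im N_{j_0}}{C(1+|N_{j_0}|)^2}.
\]
The inequality holds because real transfer matrices preserve $\Im(\bar fh)$. Since $\log|N|\in L^1_{\rm loc}(\R)$ for every Herglotz function $N$, and $I$ is arbitrary, the claim follows.
\end{proof}

\section{Large-Time Limits}\label{s:limits}

In this section $(x_n,t_n)$ is a sequence with $t_n\to\infty$, and $L_n=1+|x_n|+t_n$. After passing to a subsequence we may assume that
\[
(x_n,t_n)/L_n\to(X,T)\ne(0,0),\qquad (u,\nu)(x_n+\cdot,t_n)\to(u^\infty,\nu^\infty).
\]
A superscript $n$ denotes evaluation at $(x_n,t_n)$. By Lemma \ref{L:weyl}, $g^n\to g^\infty(\cdot\,;0)$ on $\C_+$. Our aim is to show that the limiting state is reflectionless.

We begin with bounds on $f_\pm^n$. Equations \eqref{e:Phi} and \eqref{e:norm} bound them from above, and \eqref{e:gff} then bounds them from below:
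\begin{equation}\label{e:up}
\big|\log|f_\pm^n(z)|\big|\le CL_n(|z|^2+|z|^{-1})+C|\log\Im z|,\qquad z\in\C_+.
\end{equation}
Almost everywhere on $\Sigma$, conservation of $\Im(\bar fh)$ gives $|f_\pm^n|^2\Im N_\pm^n=\Im N_\pm^0$. Consequently
\begin{equation}\label{e:flux}
-\Im g^n=|g^0|^2\big(|f_+^n|^2\Im N_-^0+|f_-^n|^2\Im N_+^0\big).
\end{equation}
Let $w=\min\{1,|g^0|^2\Im N_+^0,|g^0|^2\Im N_-^0\}$. By Proposition \ref{P:szego}, $\log w\in L^1_{\rm loc}(\Sigma^\circ)$. From \eqref{e:flux} and \eqref{e:gff},
\begin{equation}\label{e:band}
\int_\Sigma w|f_\pm^n|^2\,ds\le\pi,\qquad \big|\log|f_\pm^n|\big|\le C\Big(\big|\log|g^n|\big|+\big|\log|g^0|\big|+|\log w|\Big).
\end{equation}
The imaginary part of $\log g^n$ and the value $\log g^n(i)$ are bounded. By M.~Riesz's theorem, $\log|g^n|$ is bounded in $L^p_{\rm loc}(\R)$ for every $p<\infty$. In particular, the functions $\log|f_\pm^n|$ are uniformly integrable on compact subsets of $\Sigma^\circ$.

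We use standard facts about Hardy spaces \cite{Du70} on a half-disc $D\subset\C_+$ whose closed diameter $I$ lies in $\Sigma^\circ$. Herglotz functions are outer in $D$, so \eqref{e:norm} places $f_\pm^n$ in the Smirnov class of $D$. By \eqref{e:gff} their reciprocals belong to it too. Thus $f_\pm^n$ are outer: $\log|f_\pm^n|$ is the Poisson integral of its values on $\partial D$.

\subsection{Growth Along Rays}

\begin{lemma}\label{L:growth}
Let $\gamma:=T\Re\Omega-(X-cT)\kappa$. Then $L_n^{-1}\log|f_\pm^n|\to\pm\gamma$ locally uniformly on $\C_+$. If $s\in\E$ and $X\ne T\V(s)$, then $\psi_s(x_n,t_n)\to0$.
\end{lemma}

\begin{proof}
By \eqref{e:up}, the harmonic functions $L_n^{-1}\log|f_+^n|$ form a normal family. Let $\gamma_*$ be a subsequential limit, extended by $\gamma_*(\bar z)=\gamma_*(z)$. By \eqref{e:gff}, $L_n^{-1}\log|f_-^n|\to-\gamma_*$. From \eqref{e:up} and \eqref{e:infty},
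\[
|\gamma_*|\le C(|z|^2+|z|^{-1}),\qquad \gamma_*=\tfrac12(T\Re z-X)+O(1/|z|)\ \text{ at infinity}.
\]
In the Poisson representation of $L_n^{-1}\log|f_+^n|$ on $D$, the contribution of $I$ tends to zero by \eqref{e:band}. On the arc, \eqref{e:up} permits dominated convergence. Hence $\gamma_*$ vanishes continuously on $\Sigma^\circ$.

Near $s\in\R\setminus\Sigma$, the functions $L_n^{-1}\log|\tilde f_\pm^n|$ are subharmonic and uniformly bounded above. They converge to $\pm\gamma_*$ off the real axis, and therefore in $L^1_{\rm loc}$. So both $\gamma_*$ and $-\gamma_*$ are subharmonic as distributions, and $\gamma_*$ is harmonic on $\C\setminus\Sigma$. The sub-mean value inequality also gives
\begin{equation}\label{e:limsup}
\limsup_{n\to\infty} L_n^{-1}\log|\tilde f_\pm^n(s)|\le\pm\gamma_*(s).
\end{equation}

Now consider $\gamma_*-\gamma$. It is harmonic on $\C\setminus\Sigma$, vanishes on $\Sigma^\circ$ and at infinity, and is bounded near $z_1,z_2,z_3$. Near $0$ use the variable $\zeta=\sqrt z\in\C_+$ and reflect oddly. The bound $O(|\zeta|^{-2})$ shows that
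\[
\gamma_*-\gamma=c_2\Im\zeta^{-2}+c_1\Im\zeta^{-1}+o(1).
\]
Symmetry under $z\mapsto\bar z$ forces $c_2=0$. By \eqref{e:kappa}, there is a constant $c_3$ for which $\gamma_*-\gamma-c_3\kappa$ is bounded. This function vanishes on $\Sigma$ except at finitely many points, so it is identically zero. Its value at infinity is $-c_3/2$, whence $\gamma_*=\gamma$.

Finally, $\gamma(s)=\kappa(s)(T\V(s)-X)$ for $s\in\E$. If this is non-zero, then \eqref{e:limsup} with the appropriate sign and \eqref{e:res} give $\psi_s(x_n,t_n)\to0$.
\end{proof}

\subsection{Vanishing of the Reflection}

The next result is the main step. It expresses that radiation with spectral parameter $s$ escapes from an observer whose speed differs from $\V(s)$.

\begin{proposition}\label{P:refl}
For every $x\in\R$ we have $\Re g^\infty(s;x)=0$ for almost every $s\in\Sigma$. Moreover,
\begin{equation}\label{e:weak}
\log\Im N_\pm^n\rightharpoonup-\log|2g^\infty(\cdot\,;0)|\quad\text{weakly in }L^1_{\rm loc}(\Sigma_\pm),
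\end{equation}
where $\Sigma_\pm:=\{s\in\Sigma^\circ:\pm(X-T\V(s))>0\}$.
\end{proposition}

\begin{proof}
Replacing $x_n$ by $x_n+x$, we may take $x=0$. By Lemma \ref{L:speed}, $\Sigma_+\cup\Sigma_-$ omits only finitely many points of $\Sigma$. We work near a point $s_0\in\Sigma_+$; on $\Sigma_-$ the roles of $f_+$ and $f_-$ are exchanged. By \eqref{e:V}, the upward normal derivative of $\gamma$ at $s_0$ is negative. Let $D$ be a half-disc as above, centered at $s_0$.

\emph{Step 1: removal of the fast phase.} Let $A_n$ be an outer function on $D$ with modulus $|f_+^n|$ on $I$ and $1$ on the arc. Define $G_n$ and $B_n$ by
\[
f_+^n=A_nG_n,\qquad f_-^n=B_n/G_n,\qquad\text{so that}\quad g^n=g^0A_nB_n .
\]
Since $\log|f_+^n|$ is bounded in $L^1(I)$, the functions $\log|A_n|$ are locally bounded in $D$. Along a subsequence, $A_n\to A$ and $B_n\to B$ locally uniformly in $D$, and
\begin{equation}\label{e:AB}
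g^\infty=g^0AB.
\end{equation}
The function $L_n^{-1}\log|G_n|$ is the Poisson integral of data equal to zero on $I$ and to $L_n^{-1}\log|f_+^n|$ on the arc. These data converge in $L^1$ to the boundary values of $\gamma$. After odd reflection, $L_n^{-1}\log|G_n|$ therefore converges in $C^1$ near $s_0$. So there are a smaller concentric half-disc $D'$, with diameter $I'$, and $c_0>0$ such that
\begin{equation}\label{e:G}
|G_n(z)|\le e^{-c_0L_n\Im z}\quad\text{on }D'\text{ for large }n.
\end{equation}

\emph{Step 2: weak convergence on the boundary.} Let $O$ be a bounded outer function on $D$ with modulus $w^{1/2}$ on $I$ and $(\Im z)^2$ on the arc. On the arc, $|A_n|=1$ and $|B_n|=|g^n/g^0|\le C(\Im z)^{-2}$. By \eqref{e:band} and Smirnov's theorem, $OA_n$ and $OB_n$ are bounded in the Hardy space $H^2(D)$. By \eqref{e:G}, $OA_nG_n^2$ is bounded in $H^2(D')$ and tends to zero in $D'$. A bounded sequence in $H^2$ that converges in the interior has weakly convergent boundary values. Hence, weakly in $L^2$ on compact subsets of the interior of $I'$,
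\begin{equation}\label{e:three}
OA_n\rightharpoonup OA,\qquad OB_n\rightharpoonup OB,\qquad OA_nG_n^2\rightharpoonup0 .
\end{equation}

\emph{Step 3: the linear relation.} For almost every $s\in I$, the vectors $F_+^0$ and $\bar F_+^0$ are independent, and
\[
F_-^0=\alpha\bar F_+^0+(1-\alpha)F_+^0,\qquad \alpha=\frac1{2i\,g^0\Im N_+^0}.
\]
Since $\Phi(s;x,t)$ is real, the same relation holds at $(x_n,t_n)$. Using $|G_n|=1$ on $I$, its first component reads
\[
B_n=\alpha\bar A_n+(1-\alpha)A_nG_n^2 .
\]
Restrict this to subsets of $I'$ on which $\alpha$ and $1/O$ are bounded, and apply \eqref{e:three}. It follows that $B=\alpha\bar A$ almost everywhere on $I'$. Taking boundary values in \eqref{e:AB}, we obtain
\begin{equation}\label{e:ginf}
g^\infty=\frac{|A|^2}{2i\Im N_+^0}\quad\text{a.e. on }I',
\end{equation}
which is purely imaginary.

It remains to prove \eqref{e:weak}. The functions $\log|f_+^n|$ are uniformly integrable on $I$. Any weak limit point of the chosen subsequence has Poisson integral $\log|A|$, and so equals $\log|A|$ on $I$. Now use \eqref{e:ginf} and $|f_+^n|^2\Im N_+^n=\Im N_+^0$. The resulting limit does not depend on the subsequence.
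\end{proof}

\subsection{Reflectionless States}

We use the customary spectral definition of solitons on a finite-gap background.

\begin{definition}\label{d:sol}
A state is \emph{reflectionless over $\phi$} if the spectrum of $\K$ outside $\Sigma$ is a finite set $\mathcal S$ and, for every $x$, $\Re g(s;x)=0$ for almost every $s\in\Sigma$. If $\mathcal S\ne\emptyset$, we call it a \emph{soliton on $\phi$} with eigenvalues $\mathcal S$.
\end{definition}

The following argument is of a classical kind; compare \cite{Cr89,GH03}.

\begin{lemma}\label{L:rigid}
A reflectionless state over $\phi$, with normalized eigenfunctions $\psi_s$, satisfies
\begin{equation}\label{e:alg}
g(z;x)=\frac1{R(z)}\Big(z-c+u(x)+\sum_{s\in\mathcal S}\frac{R(s)\psi_s(x)^2}{z-s}\Big).
\end{equation}
If $\mathcal S=\emptyset$, then $u$ is a translate of $\phi$ and $\nu=u_x^2\,dx$.
\end{lemma}

\begin{proof}
The argument of $g$ equals $-\pi/2$ almost everywhere on $\Sigma$. Off $\Sigma$ it takes the values $0$ and $-\pi$, with finitely many jumps. By the exponential representation of the Herglotz function $-g$, $g$ is a rational function that is regular on $\Sigma$, multiplied by factors $(z-e)^{\pm1/2}$ with $e\in\partial\Sigma$. So $Rg$ is rational and its finite poles lie in $\mathcal S$. The residues and the expansion $g=z^{-1}+uz^{-2}+\cdots$ give \eqref{e:alg}.

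Let $\mathcal S=\emptyset$ and $y=c-u$, so that $g=(z-y)/R$. Since $\Im g\le0$ on both bands, $z_3\le y\le z_2$. Put $g_1=(f_+h_-+f_-h_+)/W$ and $g_2=2h_+h_-/W$, where $W=W(F_+,F_-)$. Then $g_1^2-gg_2=1$, and \eqref{e:sys} gives
\[
zg'=u_xg+g_1,\qquad 2zg_1'=g_2+(z^2-2zu-\nu)g .
\]
The first equation yields $g_1=yu_x/R$. Eliminating $g_2$ from the second, we obtain the identity of measures
\[
2z(z-y)(yu_x)'-(z^2-2zu-\nu)(z-y)^2=y^2u_x^2-z\Pi(z),
\]
which is polynomial in $z$. Its constant term gives $\nu=u_x^2\,dx$. The coefficient of $z^2$ gives
\[
2(yu_x)'+u_x^2-y^2-4uy+c^2+2E=0 .
\]
This is a regular second order equation, which $\phi$ also satisfies, and it shows that $u$ is smooth. Setting $z=y$ now gives $yu_x^2=\Pi(y)$. Thus $(u,u_x)$ lies on the closed orbit of $\phi$, and $u$ is a translate of $\phi$.
\end{proof}

\begin{remark}
Since $\psi_s(x)\to0$ as $|x|\to\infty$, Lemmas \ref{L:weyl}(iv) and \ref{L:rigid} show that a soliton on $\phi$ approaches the translates of $\phi$ at both ends. The next coefficient at infinity in \eqref{e:alg} gives
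\[
\tfrac12u^2-cu+P+E=\sum_{s\in\mathcal S}R(s)\psi_s^2 ,
\]
which is the profile equation of $\phi$ with a localized source.
\end{remark}

\section{Proof of Theorem \ref{T:main}}\label{s:proof}

Global existence and boundedness are part of Proposition \ref{P:flow}. Let $x_s(t)$ be the curves of Lemma \ref{L:center}. Given $t_n\to\infty$, choose $x_n$ within $C_s$ of $x_s(t_n)$ such that $|\psi_s(x_n,t_n)|\ge1/C_s$. By Lemma \ref{L:growth}, every limiting direction of this sequence satisfies $X=T\V(s)$. Hence $x_s(t)/t\to\V(s)$.

Now let $(x_n,t_n)$ be any sequence as in Section \ref{s:limits}. By Lemma \ref{L:weyl}(iv) the spectral measures converge weakly. They are all supported in the closed set $\Sigma\cup\E$, in which the points of $\E$ are isolated. So $\rho_x^\infty$ is supported in $\Sigma\cup\E$, and
\begin{equation}\label{e:atoms}
\rho_x^\infty(\{s\})=\lim_{n\to\infty}\psi_s(x_n+x,t_n)^2,\qquad s\in\E .
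\end{equation}

Suppose that $|x_n-x_s(t_n)|\to\infty$ for every $s\in\E$. By Lemma \ref{L:center}, all the masses \eqref{e:atoms} vanish. By Proposition \ref{P:refl} and Lemma \ref{L:rigid}, $u^\infty$ is a translate of $\phi$ and $\nu^\infty=(u_x^\infty)^2dx$. The derivatives $u_x(x_n+\cdot,t_n)$ converge weakly in $L^2_{\rm loc}$, and their squares are dominated by measures converging to $\nu^\infty$. Therefore
\begin{equation}\label{e:strong}
u(x_n+\cdot,t_n)\to\phi(\theta+\cdot)\quad\text{in }H^1_{\rm loc}(\R)\text{ for some }\theta .
\end{equation}
If (i) failed for some $\eps$, then exhausting $\E$ by finite sets and letting $r\to\infty$ would produce such a sequence with $d(x_n,t_n)\ge\eps$. This contradicts \eqref{e:strong}.

For (ii), take $x_n=x_s(t_n)$. The functions $\psi_s(x_n+\cdot,t_n)$ are equicontinuous, so Lemma \ref{L:center} and \eqref{e:atoms} show that $s$ is an eigenvalue of the limiting state. If $s'\in\E$ is another one, then $x_{s'}(t_n)-x_s(t_n)$ is bounded, and so $\V(s')=\V(s)$. By Lemma \ref{L:speed}, there are at most three eigenvalues in all. Proposition \ref{P:refl} shows that the limit is a soliton on $\phi$.

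The first claim in (iii) follows from (i) and the bound $|\V(s)-c|\ge2\delta$ of Lemma \ref{L:speed}. If $\E=\emptyset$, then (i) gives $\sup_xd(x,t)\to0$. Conversely, suppose that $\sup_xd(x,t)\to0$, and choose $t_n\to\infty$ with $\tilde\nu(t_n)=0$. Every limiting state along these times is a translate of $(\phi,(\phi')^2dx)$, which has no spectrum outside $\Sigma$. By (ii), $\E$ is empty.\qed

\section{Proof of Theorem \ref{T:phase}}\label{s:phase}

We express $x-ct$ by a trace formula and pass to the limit in each term. Since $u_0-\phi$ has compact support, we may take $\tilde F_\pm$ to be the Jost solutions. At $t=0$ and for large $\pm x$, they equal the Floquet solutions of $\phi$ with initial vectors $\mathbf e_\pm$. They are holomorphic on $\C\setminus\Sigma$, continue analytically across $\Sigma^\circ$, and are meromorphic in $\sqrt{z-z_i}$ near $z_i$. Define
\begin{equation}\label{e:T}
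\T:=\frac{4N_\phi}{W(\tilde F_+,\tilde F_-)},\qquad\text{so that}\quad \tilde f_+\tilde f_-=\frac{2N_\phi g}{\T}.
\end{equation}
On $\Sigma^\circ$, as in \eqref{e:flux},
\begin{equation}\label{e:flux2}
|\tilde f_\pm|^2\Im N_\pm=|N_\phi|,\qquad -\Im g=\frac{|\T|^2}{4|N_\phi|}\big(|\tilde f_+|^2+|\tilde f_-|^2\big).
\end{equation}
It follows that $|\T|\le1$ and
\begin{equation}\label{e:UI}
\big|\log|\tilde f_+|\big|\le C+\big|\log|N_\phi g|\big|+\big|\log|\T|\big| .
\end{equation}
By \eqref{e:Phi}, $|\T|^{-1}\le e^{C/|s|}(|N_\phi|+|N_\phi|^{-1})$ on $\Sigma^\circ$. The weight $1/|\Omega|$ is $O(|s|^{1/2})$ at $0$ and lies in $L^{3/2}(\Sigma)$. Recall also that $\log|g|$ is bounded in every $L^p(\Sigma)$, $p<\infty$. So \eqref{e:UI} shows that $\log|\tilde f_+|/|\Omega|$ is uniformly integrable on $\Sigma$ as $(x,t)$ varies.

For fixed $(x,t)$, the functions $\tilde f_+$ and $1/\T$ are holomorphic in $\zeta=z^{-1/2}$ for large $|\zeta|$, and are bounded there by $e^{C|\zeta|^2}$. By Jensen's formula,
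\begin{equation}\label{e:count}
\#\{s\in\E:\ s<-\eps\}=O(1/\eps),
\end{equation}
while $\E\cap(0,\infty)$ is finite. Since $\Theta(s)=O(|s|^{3/2})$ as $s\uparrow0$, the sum in \eqref{e:phase} converges. In the gap $(z_3,z_2)$ the two choices of endpoint give the same $\Theta$ modulo $\ell$, because \eqref{e:profile} implies $\int_{z_3}^{z_2}ds/|\Omega|=\ell$.

\begin{lemma}\label{L:trace}
For all $(x,t)$ we have, modulo $\ell$,
\begin{equation}\label{e:trace}
x-ct=\frac1\pi\int_\Sigma\log|\tilde f_+(s;x,t)|\,\Im\frac1{\Omega(s)}\,ds+\sum_{s\notin\Sigma:\ \tilde f_+(s;x,t)=0}\Theta(s),
\end{equation}
where zeros are counted with multiplicity.
\end{lemma}

\begin{proof}
The function $H=e^{-t\Omega}\tilde f_+$ has no zeros in $\C_+\cup\Sigma^\circ$. By \eqref{e:infty} and \eqref{e:floq}, it has a logarithm on $\C_+$ that tends to $-\frac12(x-ct)$ at infinity. We integrate $\Omega^{-1}\log H$ around a large half-disc, indented at the singular points.

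The singularities at the $z_i$ and at the zeros of $H$ are integrable. Near $z=0$, $H$ is the product of a power of $\zeta$, an entire function of $\zeta$ of order at most two, and a function that is holomorphic and non-zero at $\zeta=\infty$. By Hadamard's factorization, the mean of $|\log H|$ over the semicircle $|z|=\eps$ is $O(\eps^{-5/4})$. This semicircle thus contributes $O(\eps^{1/4})$. Since $\Omega\sim z/2$ at infinity, we obtain
\[
x-ct=\frac1\pi\int_\R\Im\frac{\log H}{\Omega}\,ds .
\]
On $\Sigma$ the function $\Omega$ is purely imaginary, which gives the integral in \eqref{e:trace}. Off $\Sigma$, both $\Omega$ and $H$ are real. There $\pi^{-1}\arg H$ is an integer that vanishes near $\pm\infty$ and drops by one across each zero. Integrating it against $1/\Omega$ gives the sum, up to a multiple of $\ell$.
\end{proof}

Let $t_n\to\infty$ and $x_n=x(t_n)$. Since $v\notin\V(\E)$, we have $|x_n-x_s(t_n)|\to\infty$ for each $s\in\E$. So \eqref{e:strong} holds along a subsequence, and it suffices to prove that
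\begin{equation}\label{e:goal}
x_n-ct_n-\theta\to\vartheta(v)\pmod\ell .
\end{equation}
Adding the same constant to $x_n$ and $\theta$, we may assume that $y_*:=c-\phi(\theta)$ lies in $(z_3,z_2)\setminus\E$. Write $p_\pm=p_\pm(z;\theta)$. Then
\[
p_+p_-=2N_\phi g^\infty=\frac{z-y_*}{z-z_3},\qquad |p_+|=|p_-|\ \text{ on }\Sigma^\circ .
\]

\emph{The integral.} By \eqref{e:weak} and \eqref{e:flux2}, $\log|\tilde f_\pm^n|\rightharpoonup\log|p_+|$ locally on $\Sigma_\pm$, and here $\Sigma_-=\{s\in\Sigma^\circ:\V(s)>v\}$. We also have $\log|g^n|\rightharpoonup\log|g^\infty|$, by the $L^p$ bounds and the convergence in $\C_+$. Using \eqref{e:T} on $\Sigma_-$ and uniform integrability, we get
\begin{equation}\label{e:intlim}
\log|\tilde f_+^n|\rightharpoonup\log|p_+|-\mathbf 1_{\Sigma_-}\log|\T|\quad\text{weakly in }L^1(\Sigma,ds/|\Omega|).
\end{equation}

\emph{The sum.} By \eqref{e:T} and the maximum principle, $\tilde f_+^n\tilde f_-^n\to p_+p_-/\T$ locally uniformly on $\C\setminus\Sigma$. The limit has simple zeros at $y_*$ and at the points of $\E$. By Hurwitz's theorem each of these attracts exactly one zero of the product, and we must decide to which factor it belongs.

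Suppose that $\tilde f_\pm^n$ has no zero in a fixed disc about a real point, along a subsequence. Then $N_\pm^n$ is holomorphic there, and its Herglotz measure does not charge the diameter. By Lemma \ref{L:weyl}(iv), it converges uniformly on a smaller disc. At $y_*$ this is impossible for the sign with $p_\pm(y_*)=0$, since the limiting Weyl function then has a pole. At $s\in\E$ with $\V(s)>v$ it is impossible for the sign $+$. Indeed, $x_s(t_n)-x_n\to+\infty$, so \eqref{e:mono} and Lemma \ref{L:center} give
\[
\partial_zN_+^n(s)\ge\frac1{\psi_s(x_n,t_n)^2}\int_{x_n}^\infty\big((\psi_s')^2+\tfrac14\psi_s^2\big)\,dx\to\infty .
\]
In the same way it is impossible for the sign $-$ when $\V(s)<v$. Thus, away from $\Sigma$, the zeros of $\tilde f_+^n$ converge to the zeros of $p_+$ and the points $s\in\E$ with $\V(s)>v$.

It remains to control the zeros near $\partial\Sigma$. The zeros and poles of $g^n$ lie in a fixed bounded interval and interlace in each component of $\R\setminus\Sigma$. By \eqref{e:T}, the number of zeros of $\tilde f_+^n$ in a subinterval of $\R\setminus\Sigma$ exceeds the number of points of $\E$ there by at most one. By \eqref{e:count}, the zeros within $\eps$ of $\Sigma$ therefore contribute $O(\eps^{1/2})$ modulo $\ell$ to \eqref{e:trace}, uniformly in $n$.

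We now subtract from \eqref{e:trace} at $(x_n,t_n)$ the same formula for the unperturbed wave at $(\theta,0)$. The terms involving $p_+$ cancel in the limit, and \eqref{e:intlim} together with the convergence of the zeros gives \eqref{e:goal}. Finally, $c\notin\V(\E)$ by Lemma \ref{L:speed}.\qed

\appendix
\section{Conservative Solutions Without Decay}\label{a:flow}

Here we prove Proposition \ref{P:flow}. The Lagrangian formulation follows \cite{BC07,HR07}. The total energy is now infinite, and the global bound comes from the spectrum instead.

\emph{Local existence.} Let $Y_0$ be the inverse of $x\mapsto x+\int_0^x(u_0')^2$, and let $U_0=u_0\circ Y_0$ and $Z_0=1-Y_0'$. Consider
\begin{equation}\label{e:lag}
Y_t=U,\qquad U_t=-Q,\qquad Z_t=2(U^2-P)U_\xi,
\end{equation}
where, with $\sigma=\sgn(\xi-\xi')$,
\[
(P,Q)(\xi)=\frac14\int(1,-\sigma)\,e^{-\sigma(Y(\xi)-Y(\xi'))}\,(2U^2Y_\xi+Z)(\xi')\,d\xi'.
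\]
These functions satisfy $P_\xi=QY_\xi$ and $Q_\xi=(P-U^2)Y_\xi-Z/2$. Because the datum is a state, $|Y_0(\xi)-Y_0(\xi')|\ge c_0|\xi-\xi'|-1$ for some $c_0>0$. The right side of \eqref{e:lag} is therefore Lipschitz on bounded sets of $(Y-Y_0,U,Z)\in W^{1,\infty}\times W^{1,\infty}\times L^\infty$, and there is a unique local solution.

The triple $(Y_\xi,U_\xi,Z)$ solves a linear system whose coefficients depend only on $U^2-P$. This system preserves the half-cone $Y_\xi Z=U_\xi^2$, $Y_\xi+Z>0$, on which $Y_\xi,Z\ge0$. We define the conservative solution by
\[
u(Y(\xi,t),t)=U(\xi,t),\qquad\nu(t)=Y(\cdot,t)_*(Z\,d\xi).
\]
The passage to Eulerian variables is local and is the same as in \cite{BC07,HR07}. It shows that $(u,\nu)(t)$ is a state, that $u_t+uu_x+P_x=0$ weakly, and that $\tilde\nu(t)$ is the image of $Z\,d\xi$ restricted to $\{Y_\xi=0\}$. Where $Y_\xi=0$ we have $\partial_t^2Y_\xi=Z/2>0$, so these zeros are isolated in time. By Fubini's theorem, $\tilde\nu(t)=0$ for almost every $t$.

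\emph{The Lax pair.} Set
\[
\mathbf A=\frac1{2z}\begin{pmatrix}U_\xi&Y_\xi\\ (z^2-2zU)Y_\xi-Z&-U_\xi\end{pmatrix},\qquad
\mathbf B=\begin{pmatrix}0&-\frac12\\ P-U^2+zU-\frac12z^2&0\end{pmatrix}.
\]
Substituting \eqref{e:lag} and the formulas for $P_\xi$ and $Q_\xi$ gives $\mathbf A_t-\mathbf B_\xi+[\mathbf A,\mathbf B]=0$. Solve $\Phi_\xi=\mathbf A\Phi$ at $t=0$ with $\Phi=I$ at $\xi=0$, and then solve $\Phi_t=\mathbf B\Phi$ for each $\xi$. The difference $\Phi_\xi-\mathbf A\Phi$ satisfies the same linear equation in $t$ with zero data, so it vanishes.

We define $\Phi(z;x,t)$ by evaluating at the smallest $\xi$ with $Y(\xi,t)=x$. The equation $\Phi_\xi=\mathbf A\Phi$ then becomes \eqref{e:sys}. On compact time intervals $\mathbf B$ and $Y-Y_0$ are bounded uniformly in $\xi$, so decay and exponential decay at $\pm\infty$ are preserved. In particular, \eqref{e:gff} holds on the interval of existence.

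\emph{Global bounds.} Let $\Lambda=\|\K(0)\|$. The functions $g^0$ and $N_\pm^0$ are holomorphic and real on $\R\setminus[-\Lambda,\Lambda]$, as in the proof of Lemma \ref{L:weyl}(iii). By \eqref{e:norm} and \eqref{e:gff}, so is $g(\cdot\,;x,t)$. Hence $\|\K(t)\|\le\Lambda$, and Lemma \ref{L:weyl}(i) gives
\[
P+\tfrac12u^2\le\Lambda^2 .
\]
This bounds the states uniformly in time. It also bounds $U$, $P$ and $|Q|\le P$, so $(Y_\xi,U_\xi,Z)$ grows at most exponentially and the solution is global.

To reach $(x,t)$, follow the characteristic $\xi=0$ up to time $t$, and then move a distance at most $|x|+C|t|$ in space. Gronwall's inequality on the two segments gives \eqref{e:Phi}. On the first segment $\partial_t\log f_+=N_+$ for almost every time. On the second, $\partial_x\log f_+=(u_x-2N_+)/2z$. Lemma \ref{L:weyl}(iii) and $Y_t=U$ now give
\[
\log f_+=\tfrac12\big(zt-Y(0,t)\big)-\tfrac12\big(x-Y(0,t)\big)+O(L/|z|),
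\]
which is \eqref{e:infty}.\qed

\end{document}
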